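\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,times,amsmath,amsthm,amssymb,enumerate}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\coh}{\mathrm{coh}}
\newcommand{\Pro}{\mathrm{Pro}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\IndCoh}{\mathrm{IndCoh}}
\newcommand{\Strat}{\mathrm{Strat}}
\newcommand{\Crys}{\mathrm{Crys}}
\newcommand{\Cons}{\mathrm{Cons}}
\newcommand{\DMod}{\mathrm{DMod}}
\newcommand{\Dhol}{D^b_{\mathrm{hol}}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\opp}{\mathrm{op}}
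\newcommand{\id}{\mathrm{id}}
\newcommand{\Tot}{\mathop{\mathrm{Tot}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title{Pro-coherent crystals and holonomic $\calD$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bounded derived category of Deligne's constructible pro-coherent crystals on a variety in characteristic $0$ is equivalent to the category of holonomic complexes of $\calD$-modules. The variety may be singular and the connections may be irregular; the case of regular connections over $\C$ follows from theorems of Deligne and Nori. This gives Deligne's coefficients the algebraic formalism of six operations that Grothendieck asked for. We also show that all bounded complexes of $\calD$-modules on a singular variety are described by classical stratifications on the variety itself, with no embedding and no derived structure.
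\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $X$ be a variety over a field $k$ of characteristic $0$. The algebraic counterparts of local systems on $X$ are Grothendieck's coherent crystals \cite{Gro68}. A coherent crystal is locally free, so it cannot model a constructible sheaf whose rank jumps. In lectures given in 1970, Deligne \cite{Del70} removed this defect by allowing pro-coherent sheaves. If $I$ is the ideal of a closed subvariety $Z$, then the towers $\{\calO_X/I^n\}$ and $\{I^n\}$ are crystals; they play the roles of the constant sheaf on $Z$ and of the extension by zero from $X - Z$. Call a pro-coherent crystal {\em constructible} if it is coherent on each piece of a finite partition of $X$, and write $\Cons(X)$ for the category of these. For $k = \C$, Deligne showed that the objects of $\Cons(X)$ with regular singularities are equivalent to algebraically constructible sheaves.

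The coefficients that came into general use were instead the holonomic $\calD$-modules, whose derived category $\Dhol(X)$ carries the six operations. Grothendieck returned to Deligne's theory in \cite{ReS}. He asked for a formalism of six operations for these ``de Rham--Deligne coefficients'', developed algebraically over any field of characteristic $0$, and for their precise relation with $\calD$-modules. The purpose of this note is to solve this problem. Write $\Strat(X)$ for the category of pro-coherent sheaves on $X$ with a stratification in the classical sense, i.e., a descent datum on the infinitesimal neighbourhoods of the diagonal in $X \times X$.

\begin{theorem*}
Let $X$ be a separated scheme of finite type over a field of characteristic $0$.
\begin{enumerate}
\item The category $\Strat(X)$ is abelian and is equivalent to the category of pro-coherent crystals on $X$. Its bounded derived category is anti-equivalent to the category of bounded complexes of $\calD$-modules on $X$.
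\item There is an equivalence $D^b(\Cons(X)) \simeq \Dhol(X)$, compatible with inverse images.
\end{enumerate}
\end{theorem*}

The precise statements are Proposition \ref{prop:tstructure} and Theorems \ref{thm:strat} and \ref{thm:main}. Part (2) is the main result, and it does not follow from (1): it asserts that every higher extension between constructible crystals can be written using constructible crystals alone. It implies that $D^b(\Cons(-))$ has the six operations, and that direct images are derived functors in the ordinary sense (Corollary \ref{cor:six}).

For example, let $L$ be the connection $d + 2t\,dt$ on $\A^1$, which is irregular at infinity. Its de Rham cohomology is one-dimensional and sits in degree $1$. A generator defines an extension of $\calO$ by $L$ with no cohomology at all; this is the differential equation satisfied by $\int e^{t^2} dt$. The heart of our proof is that every constructible crystal on $\A^n$ can be made acyclic by adjoining such integrals, one variable at a time (Proposition \ref{prop:acyclic}).

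Several earlier results lie close to ours. For regular connections over $\C$, part (2) follows from Deligne's theorem, the Riemann--Hilbert correspondence and Nori's theorem \cite{Nor02} on the derived category of constructible sheaves, and we claim nothing new in that case. Nori's theorem was extended to $\ell$-adic sheaves by Barrett \cite{Bar}, and to Nori motives and mixed Hodge modules by Tubach \cite{Tub}. Beilinson \cite{Bei87} showed that $\Dhol(X)$ is the derived category of a different abelian category, that of holonomic modules. For smooth $X$, the constructible $t$-structure on holonomic complexes was found by Kashiwara \cite{Kas04}, and stratified pro-modules were related to differential complexes by Fiorot \cite{Fio}. The exchange of ind-coherent and pro-coherent sheaves by duality is a familiar idea (compare \cite{Del66} and \cite[Lecture VIII]{Sch}). A $p$-adic comparison at the level of abelian categories is due to Le Stum and Lazda; see \cite{Laz}. To our knowledge, (2) was not known for irregular connections, and (1) was not known for singular $X$.

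\subsection*{A sketch of the proof}
By Serre duality, a complex of $\calD$-modules is a crystal of pro-coherent complexes. The projections $X \times X \to X$ are flat however singular $X$ is, and completion along the diagonal is exact on pro-objects by the Artin--Rees lemma. It follows that every stratified pro-coherent sheaf is flat. Derived and classical stratifications therefore agree, and (1) follows. For (2) we use Nori's method, which reduces the problem to a base change property of a linear projection $\A^n \to \A^{n-1}$. For irregular connections this property can fail, because the irregularity at infinity may vary from fibre to fibre. We show that it holds if the centre of projection is a general point at infinity: the connection then has a good formal structure there, and this forces {\em every} fibre to be non-characteristic at infinity after a ramified cover. The idea of choosing co-ordinates to control wild ramification appears in characteristic $p$ in the work of Achinger \cite{Ach17}.

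\subsection*{Organisation of this note}
In \S \ref{sec:pro} we prove the flatness statement. We compare stratified modules with $\calD$-modules in \S \ref{sec:crystals}. Constructible crystals are treated in \S \ref{sec:main}, and \S \ref{sec:consequences} records some consequences.

\subsection*{Notation and conventions}
We fix a field $k$ of characteristic $0$. All schemes are separated and of finite type over $k$, and products are taken over $k$. We write $X(m)_n$ for the $n$-th infinitesimal neighbourhood of the diagonal $\Delta$ in $X^{m+1}$. For fixed $n$, these form a simplicial scheme.

Derived categories are regarded as stable $\infty$-categories, and $t$-structures are indexed cohomologically. We often use that a conservative $t$-exact functor detects whether an object lies in degrees $\leq a$, or in degrees $\geq a$. A map $A \to B[q]$ is {\em killed} by $B \to B'$ if the composite $A \to B'[q]$ is zero.

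\section{Some homological algebra}
\label{sec:pro}

We first recall how to recognise a derived category, and then prove Proposition \ref{prop:flat}.

\begin{definition}
Let $\calT$ be a stable $\infty$-category with a $t$-structure whose heart is $\calA$. An object $A \in \calA$ is {\em admissible} if every map $A \to B[q]$ with $B \in \calA$ and $q > 0$ is killed by a monomorphism $B \to B'$ in $\calA$.
\end{definition}

\begin{lemma}[{see \cite[Proposition 3.1.16]{BBD}}]
\label{lem:criterion}
An object $A \in \calA$ is admissible if and only if $\Ext^q_\calA(A,B) \to \Hom_\calT(A,B[q])$ is bijective for all $B \in \calA$ and all $q$. Any object of $\calA$ in the thick subcategory of $D^b(\calA)$ generated by admissible objects is admissible. If all objects are admissible, then the realisation functor identifies $D^b(\calA)$ with the bounded objects of $\calT$.
\end{lemma}
\begin{proof}
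Both sides are $\delta$-functors of $B$ that agree for $q \leq 0$, and every Yoneda class of positive degree is killed by a monomorphism. The first claim follows by dimension shifting. The other two follow from it by the five lemma.
\end{proof}

\begin{construction}
\label{cons:pro}
For a scheme $T$, set $\calP(T) = \Pro(D^b_\coh(T))$. This category has a $t$-structure with heart $\Pro(\Coh(T))$, for which cofiltered limits are $t$-exact. An object lying in degrees $\leq a$ for every $a$ has no non-zero maps to $D^b_\coh(T)$, so it vanishes. Hence a bounded above object with no cohomology is zero.

Serre duality identifies $\calP(T)$ with $\IndCoh(T)^\opp$. For $g:T' \to T$, the functor $g^!$ on $\IndCoh$ becomes a limit preserving functor $Lg^*:\calP(T) \to \calP(T')$. It sends $F \in D^b_\coh(T)$ to the tower of truncations $\tau^{\geq -m}$ of the usual derived pullback of $F$. Thus $Lg^*$ is right $t$-exact, and it induces the termwise pullback $g^*$ on hearts. If $g$ is flat, then $Lg^*$ is $t$-exact and we write it as $g^*$.
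\end{construction}

\begin{lemma}
\label{lem:proadmissible}
Every object in the heart of $\calP(T)$ is admissible.
\end{lemma}
\begin{proof}
The assertion that $\Ext^q(A,B) \simeq \Hom(A,B[q])$ for all $A,B,q$ is self-dual. We may therefore work in $\Ind(D^b(\calA))$ with $\calA = \Coh(T)^\opp$. The heart $\Ind(\calA)$ has enough injectives, so it suffices to show that $\Hom(A,I[q]) = 0$ for $I$ injective and $q > 0$. Write $I$ as a filtered colimit of objects $I_\alpha \in \calA$.

If $A \in \calA$, then a map $A \to I[q]$ factors through some $I_\alpha[q]$. The resulting class is killed by a monomorphism $I_\alpha \to I'$, and $I_\alpha \to I$ extends to $I'$, so the map is zero. In general, $A$ is a filtered colimit of objects $A_\beta \in \calA$, and the previous case gives $\Hom(A,I[q]) = \lim^q \Hom(A_\beta,I)$. This vanishes because filtered colimits and $\Hom(-,I)$ are exact.
\end{proof}

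\begin{construction}
Let $Z \subset Y$ be a closed subscheme with ideal $I$, and let $i_n:Y_n \to Y$ be the subscheme defined by $I^{n+1}$. The {\em completion} of $E \in \calP(Y)$ along $Z$ is
\[ \Lambda_Z E = \lim_n i_{n*} Li_n^* E \in \calP(Y).\]
The functor $\Lambda_Z$ commutes with limits.
\end{construction}

\begin{lemma}
\label{lem:completion}
The functor $\Lambda_Z$ is $t$-exact, and $\Lambda_Z E = \lim_n i_{n*} i_n^* E$ for $E$ in the heart. For any $h:Y' \to Y$, the natural map $Lh^* \Lambda_Z \to \Lambda_{h^{-1}(Z)} Lh^*$ is an equivalence.
\end{lemma}
\begin{proof}
All the functors commute with cofiltered limits, so it suffices to treat a coherent sheaf $F$, and we may work locally. For $q > 0$ the tower $\{\Tor_q(F,\calO_Y/I^n)\}$ is pro-zero, by Quillen's form of the Artin--Rees lemma \cite[Lemma 3.11]{Bha12}. This gives the first two claims.

Write $I = (f_1,\dots,f_c)$, and let $K_n$ be the Koszul complex on $f_1^n,\dots,f_c^n$. The tower $\{H_q(K_n)\}$ is pro-zero for $q > 0$ \cite[Expos\'e II, Lemme 9]{SGA2}, so $\Lambda_Z = \lim_n (- \otimes K_n)$. The same holds on $Y'$. The last claim follows since $Lh^*$ commutes with limits and with tensoring by perfect complexes.
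\end{proof}

\begin{definition}
An object $E \in \calP(X)$ is {\em infinitesimally constant} if there exists an equivalence $\Lambda_\Delta p_1^* E \simeq \Lambda_\Delta p_2^* E$ in $\calP(X \times X)$. No cocycle condition is imposed.
\end{definition}

\begin{proposition}
\label{prop:flat}
Let $E \in \calP(X)$ be infinitesimally constant, and let $g:T \to X$ be any map. Then $Lg^*$ commutes with the truncations of $E$. In particular, if $E$ lies in the heart, then $Lg^* E = g^* E$.
\end{proposition}
\begin{proof}
The functors $\Lambda_\Delta p_i^*$ are $t$-exact, so the truncations of $E$ are infinitesimally constant. As $Lg^*$ is right $t$-exact, it suffices to show that $Lg^* E$ lies in degrees $\geq 0$ if $E$ does.

Let $\gamma:T \to T \times X$ be the graph of $g$, with image $\Gamma$, and let $q_1,q_2$ be the projections of $T \times X$. The functor $\Psi = \Lambda_\Gamma q_1^*$ is $t$-exact. It is also conservative, since $L\gamma^* \Psi \simeq \id$ by Lemma \ref{lem:completion}. Now $\Gamma$ is the preimage of $\Delta$ under $g \times \id:T \times X \to X \times X$. Pulling back the given equivalence along this map and using Lemma \ref{lem:completion} again, we get
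\[ \Psi(Lg^* E) \simeq \Lambda_\Gamma q_2^* E.\]
The right hand side lies in degrees $\geq 0$, and hence so does $Lg^* E$.
\end{proof}

\section{Stratified modules and $\calD$-modules}
\label{sec:crystals}

\subsection{Generalities}

We begin with the two classical notions to be compared.

\begin{definition}
Let $\mathrm{Inf}(X)$ be the category of schemes $T$ equipped with a map $T_\red \to X$. A {\em pro-coherent crystal} on $X$ consists of objects $E_T \in \Pro(\Coh(T))$ for $T \in \mathrm{Inf}(X)$, together with transitive isomorphisms $g^* E_T \simeq E_{T'}$ for the maps $g:T' \to T$ of $\mathrm{Inf}(X)$. These form a category $\Crys(X)$.

A {\em stratified module} is an object $E \in \Pro(\Coh(X))$ with isomorphisms $p_1^* E \simeq p_2^* E$ on the schemes $X(1)_n$. These are required to be compatible in $n$, to be the identity for $n = 0$, and to satisfy the cocycle condition on each $X(2)_n$. Stratified modules form a category $\Strat(X)$. All pullbacks in this definition are underived.
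\end{definition}

\begin{construction}
\label{cons:dmod}
Let $\DMod(X)$ be the $\infty$-category of $\calD$-modules (right crystals) on $X$. For smooth $X$ it is the usual derived category of $\calD_X$-modules. In general it satisfies Zariski descent and Kashiwara's lemma. Gaitsgory and Rozenblyum give two descriptions of it, with limits taken along $!$-pullbacks \cite[\S\S 2.3, 3.2]{GR14}:
\[ \DMod(X) \simeq \lim_{T \in \mathrm{Inf}(X)} \IndCoh(T) \simeq \lim_{m} \lim_n \IndCoh(X(m)_n).\]
The second uses that the formal completion of a scheme is the colimit of its classical infinitesimal neighbourhoods \cite[\S 6]{GRind}. The forgetful functor $\DMod(X) \to \IndCoh(X)$ has a left adjoint, and the resulting monad is the colimit over $n$ of the functors $p_{1*} p_2^!$ defined by $X(1)_n$ \cite[\S 3.3]{GR14}.

Set $\calC(X) = \DMod(X)^\opp$. By Construction \ref{cons:pro}, these facts become
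\begin{equation}
\label{eq:limits}
\calC(X) \simeq \lim_{T \in \mathrm{Inf}(X)} \calP(T) \simeq \lim_m \lim_n \calP(X(m)_n),
\end{equation}
with limits along the functors $Lg^*$. The functor $u:\calC(X) \to \calP(X)$ given by $E \mapsto E_X$ is conservative, and it has a right adjoint $J$ with
\begin{equation}
\label{eq:jets}
uJ(F) = \lim_n p_{1*} Lp_2^* F, \qquad p_1,p_2:X(1)_n \to X.
\end{equation}
For a map $f$ of schemes, we write $f^*$ for the functor on $\calC(-)$ induced by $f^!$ on $\DMod(-)$.
\end{construction}

\begin{proposition}
\label{prop:tstructure}
The category $\calC(X)$ has a $t$-structure for which all the functors $E \mapsto E_T$ and all the functors $f^*$ are $t$-exact. Its heart is $\Crys(X)$, and restriction gives an equivalence $\Crys(X) \simeq \Strat(X)$.
\end{proposition}
\begin{proof}
Let $E \in \calC(X)$ and $T \in \mathrm{Inf}(X)$. Both projections $T(1)_n \to T$ are maps in $\mathrm{Inf}(X)$, so $E_T$ is infinitesimally constant. By Proposition \ref{prop:flat}, the systems $\{\tau^{\leq 0} E_T\}$ and $\{\tau^{\geq 1} E_T\}$ are again compatible with all the functors $Lg^*$, so they are objects of $\calC(X)$. Mapping spaces in $\calC(X)$ are limits of mapping spaces in the categories $\calP(T)$. Hence there are no non-zero maps from a system in degrees $\leq 0$ to a system in degrees $\geq 1$. This gives the $t$-structure, and the exactness statements are clear.

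By \eqref{eq:limits}, the heart consists of the systems of pro-coherent sheaves that are compatible with {\em derived} pullback, indexed either by $\mathrm{Inf}(X)$ or by the schemes $X(m)_n$. It is therefore a full subcategory both of $\Crys(X)$ and of $\Strat(X)$.

Conversely, let $E \in \Crys(X)$. By Lemma \ref{lem:completion}, the completions $\Lambda_\Delta p_i^* E_T$ are computed by underived pullbacks, so $E_T$ is infinitesimally constant. Proposition \ref{prop:flat} gives $Lg^* E_T = g^* E_T$ for all $g$, so $E$ lies in the heart. If $E \in \Strat(X)$, the same argument shows that every derived pullback of $E$ is underived. The pullbacks of $E$ to the schemes $X(m)_n$ are therefore compatible with derived pullback, and $E$ again lies in the heart.
\end{proof}

From now on we identify crystals with stratified modules.

\subsection{The derived category of stratified modules}

Let $\DMod^b(X) \subset \DMod(X)$ consist of the objects which, locally on $X$ and after a closed immersion into a smooth scheme, are bounded complexes of $\calD$-modules.

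\begin{theorem}
\label{thm:strat}
The realisation functor gives an equivalence $D^b(\Strat(X)) \simeq \DMod^b(X)^\opp$.
\end{theorem}
\begin{proof}
We first check that $\DMod^b(X)^\opp$ consists of the bounded objects of $\calC(X)$. The question is local. Direct image along a closed immersion is $t$-exact on $\calC(-)$, as one sees by restricting to the subscheme and to its complement. So we may assume that $X$ is smooth. In that case the claim holds because Serre duality moves cohomological degrees by at most $\dim(X)$.

By Lemma \ref{lem:criterion}, it remains to kill a given map $\alpha:A \to B[q]$, with $A,B \in \Strat(X)$ and $q > 0$, by a monomorphism. The maps $p_1$ in \eqref{eq:jets} are finite and $\Lambda_\Delta p_2^*$ is $t$-exact. Thus $uJ$ is $t$-exact, and hence so is $J$. By Lemma \ref{lem:proadmissible}, some monomorphism $uB \to F$ of pro-coherent sheaves kills $u(\alpha)$. By adjunction, the composite $B \to JuB \to JF$ kills $\alpha$. Its second map is a monomorphism since $J$ is $t$-exact. Its first map is one since it splits after applying $u$.
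\end{proof}

\section{Constructible crystals and holonomic complexes}
\label{sec:main}

\subsection{Statement of the main theorem}

We now single out Deligne's coefficients and match them with holonomic complexes.

\begin{definition}
A crystal $E$ on $X$ is {\em coherent} if the pro-object $E_X$ is isomorphic to a coherent sheaf. It is {\em constructible} if $X$ has a finite partition into locally closed subschemes on each of which $E$ is coherent. Constructible crystals form a full subcategory $\Cons(X) \subset \Crys(X)$.
\end{definition}

We use the standard theory of $\Dhol(X) \subset \DMod(X)$; see \cite[Chapter 3]{HTT} for smooth $X$, from which the general case follows by Kashiwara's lemma and glueing. Thus we have a duality $\mathbf{D}$ and functors $f_*$, $f^!$, $f^* = \mathbf{D} f^! \mathbf{D}$ and $f_! = \mathbf{D} f_* \mathbf{D}$. They satisfy the usual adjunctions, base change and projection formulas, and they commute with extension of the ground field. We write $\otimes$ for the tensor product for which $f^*$ is monoidal, and $\one$ for its unit. We set $H^q(X,K) = \Hom(\one,K[q])$. For $\pi:X \times \A^1 \to X$, the unit $\id \to \pi_* \pi^*$ is an equivalence.

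An object of $\DMod(X)$ lies in $\Dhol(X)$ if and only if $X$ has a finite partition into smooth locally closed subschemes on which its $!$-restrictions are bounded with $\calO$-coherent cohomology; see \cite[Theorem 3.3.1]{HTT}, the converse being given by the localisation triangles.

\begin{proposition}
\label{prop:holonomic}
Embed $\Dhol(X)$ in $\calC(X) = \DMod(X)^\opp$ by means of $\mathbf{D}$. This embedding commutes with $f^*$, and its essential image consists of the bounded objects with constructible cohomology. Hence $\Dhol(X)$ has a bounded $t$-structure with heart $\Cons(X)$.
\end{proposition}
\begin{proof}
The first claim holds by definition. By the criterion just recalled, $E \in \calC(X)$ lies in the image if and only if $E_Z \in D^b_\coh(Z)$ for each piece $Z$ of some partition into smooth subschemes. The functors $E \mapsto E_Z$ are $t$-exact by Proposition \ref{prop:tstructure}, and they are jointly conservative by the localisation triangles. So the condition says that $E$ is bounded and that each $H^i(E)$ is coherent on each $Z$.
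\end{proof}

From now on $\Dhol(X)$ carries this $t$-structure. On a smooth scheme of dimension $d$, a coherent crystal is a vector bundle $M$ with integrable connection, and it corresponds to the complex of $\calD$-modules $M[-d]$. The stalks $x^*$ at closed points $x$ are $t$-exact and jointly conservative on $\Dhol(X)$. It follows that $\otimes$ is $t$-exact, that $f_!$ is $t$-exact for quasi-finite $f$, and that $f_*$ is $t$-exact for finite $f$.

\begin{theorem}
\label{thm:main}
For every scheme $X$, the realisation functor $D^b(\Cons(X)) \to \Dhol(X)$ is an equivalence.
\end{theorem}

We prove a base change statement in \S \ref{ss:basechange}, use it to construct acyclic crystals in \S \ref{ss:acyclic}, and deduce the theorem in \S \ref{ss:proof}.

\subsection{Base change at infinity}
\label{ss:basechange}

We need the Levelt--Turrittin decomposition at a general point of a divisor, in the following form.

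\begin{theorem}[{\cite[\S 3.2]{Mal96}; see also \cite[\S 5.1]{Ked11}}]
\label{thm:LT}
Assume $k$ is algebraically closed. Let $H$ be a smooth connected divisor in a smooth variety $Y$, and let $L$ be a vector bundle with integrable connection on $Y - H$. There are a dense open subset $H^\circ \subset H$ and an integer $e \geq 1$ with the following property. Let $P \in H^\circ(k)$, let $(y,z) = (y_1,\dots,y_{n-1},z)$ be local co-ordinates at $P$ with $H = \{z = 0\}$, and put $z = v^e$. Then the pullback of $L$ to $k[[y,v]][1/v]$ is an iterated extension of rank one connections with generators $v^\alpha e^{\varphi}$. Here $\alpha \in k$, and either $\varphi = 0$ or $\varphi = v^{-a} g$ with $a > 0$ and $g \in k[[y,v]]^\times$.
\end{theorem}

The next lemma turns such a decomposition into a statement about characteristic varieties.

\begin{lemma}
\label{lem:nonchar}
Assume $k$ is algebraically closed. Let $N$ be a coherent $\calD$-module on a smooth variety with local co-ordinates $(w_1,\dots,w_{n-1},v)$ at a closed point $x$, and set $R = k[[w,v]]$. Suppose that $R \otimes N$ is an iterated extension of modules $R[1/v] \cdot v^\alpha e^\varphi$, where $\alpha \in k$ and either $\varphi = 0$ or $\varphi = v^{-a} g$ with $a > 0$ and $g \in R^\times$. Then the curve $\{w = 0\}$ is non-characteristic for $N$ at $x$.
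\end{lemma}
\begin{proof}
A good filtration on $N$ induces one on $R \otimes N$, so the fibre at $x$ of the characteristic variety can be computed from $R \otimes N$. Characteristic varieties take extensions and finite sums to unions. It therefore suffices to treat the cyclic module generated by one element $\sigma = v^\beta e^\varphi$ with $\beta \in k$.

If $\varphi = 0$, put $c_i = 0$. Otherwise, put
\[ c_i = \frac{\partial_{w_i} \varphi}{v \partial_v \varphi} = \frac{\partial_{w_i} g}{-ag + v \partial_v g}.\]
This lies in $R$, as the last denominator is a unit. In both cases $\partial_{w_i} - c_i v \partial_v + \beta c_i$ kills $\sigma$. At the point $x$, the symbol of this operator equals that of $\partial_{w_i}$. Hence every characteristic covector at $x$ is a multiple of $dv$, and no non-zero multiple of $dv$ is conormal to $\{w = 0\}$.
\end{proof}

\begin{proposition}
\label{prop:basechange}
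Let $n \geq 1$, and let $V \subset \A^n$ be a non-empty hypersurface with complement $j:U \to \A^n$. Let $L$ be a coherent crystal on $U$, and put $F = j_! L$. Then there is a linear projection $\pi:\A^n \to \A^{n-1}$ such that $\pi|_V$ is finite and $\pi_* F$ is concentrated in degree $1$.
\end{proposition}
\begin{proof}
Suppose first that $n = 1$. Since $j$ is affine, $F[1]$ is a single $\calD$-module. Its de Rham complex on the affine line has two terms, so $H^q(\A^1,F) = 0$ for $q \neq 0,1$. A non-zero map $\one \to F$ restricts to a non-zero horizontal section of $L$, so it is injective over $U$. Its kernel is then supported on $V$, and is non-zero because the stalks of $F$ along $V$ vanish. This is impossible, as $x^! \one$ lies in degree $2$ for every closed point $x$. Thus $H^0(\A^1,F) = 0$.

Now let $n \geq 2$. Let $H \subset \P^n$ be the hyperplane at infinity, and let $\overline{V}$ be the closure of $V$. Apply Theorem \ref{thm:LT} over $\overline{k}$ to $L$ and the divisor $H - \overline{V}$ in $\P^n - \overline{V}$. Since $k$ is infinite, the resulting open set contains a $k$-point $P$. Choose linear co-ordinates so that $P$ is the direction of the $x_n$-axis, and let $\pi = (x_1,\dots,x_{n-1})$. As $P \notin \overline{V}$, the map $\pi|_V$ is finite, and hence surjective. For the rest of the proof we may assume $k = \overline{k}$.

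Put $S = \A^{n-1}$, and let $\epsilon:\A^n \to S \times \P^1$ be the open immersion. Fix $s \in S(k)$ and let $\ell = \{s\} \times \P^1$. We claim that
\begin{equation}
\label{eq:star}
(\epsilon_* F)|_\ell \ \text{ is the $*$-extension of its restriction to } \ell - \{\infty\},
\end{equation}
where restriction means $*$-pullback. Granting this, proper base change identifies the stalk of $\pi_* F$ at $s$ with the cohomology of $F$ on the line $\pi^{-1}(s)$. This line meets $V$ in a non-empty finite set. By the case $n = 1$, the stalk lies in degree $1$, and the proposition follows.

Claim \eqref{eq:star} is local at the point $(s,\infty)$. The functions $w_i = x_i - s_i$ and $z = 1/x_n$ are co-ordinates there. The set $V$ is closed in $S \times \P^1$, so we may work on a neighbourhood $\Omega$ of $(s,\infty)$ that misses $V$. Let $\rho:\Omega' \to \Omega$ be the cover $z = v^e$. Let $N$ be the $*$-extension across $\{v = 0\}$ of the connection $\rho^* L$.

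The functions $y_i = x_i/x_n$ and $z$ are co-ordinates on $\P^n$ at $P$. The formula $y_i = (w_i + s_i) v^e$ defines a local homomorphism $k[[y,v]] \to k[[w,v]]$, which takes units to units. Pulling back the decomposition of Theorem \ref{thm:LT} along it, we see that $N$ satisfies the hypothesis of Lemma \ref{lem:nonchar}. So the curve $i:\{w = 0\} \to \Omega'$ is non-characteristic for $N$ at $v = 0$. It is also non-characteristic at its other points, where $N$ is a vector bundle.

Non-characteristic inverse image commutes with duality \cite[Theorem 2.7.1]{HTT}, so $i^* N$ is a shift of $i^! N$. By base change, $i^! N$ is a $*$-extension across $v = 0$. Hence the same holds for $i^* N$. By proper base change for $\rho$, the restriction of $\rho_* N$ to $\ell$ is then a $*$-extension across $\infty$. Finally, $\rho$ is finite \'etale away from $z = 0$, so $\epsilon_* F|_\Omega$ is a direct summand of $\rho_* N[-n]$. This proves \eqref{eq:star}.
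\end{proof}

\subsection{Acyclic crystals}
\label{ss:acyclic}

With Proposition \ref{prop:basechange} in hand, we can run Nori's induction \cite[\S 2]{Nor02}.

\begin{proposition}
\label{prop:acyclic}
Every $F \in \Cons(\A^n)$ embeds in some $F' \in \Cons(\A^n)$ with $H^q(\A^n,F') = 0$ for all $q > 0$.
\end{proposition}
\begin{proof}
We use induction on $n$, the case $n = 0$ being trivial. Choose a non-empty hypersurface $i:V \to \A^n$ such that $F$ is coherent on its complement $j:U \to \A^n$. There is an exact sequence
\[ 0 \to F_0 \to F \to i_* i^* F \to 0, \qquad F_0 = j_! j^* F.\]
Choose $\pi$ for $F_0$ as in Proposition \ref{prop:basechange}, so that $\pi_* F_0 = Q_0[-1]$ with $Q_0 \in \Cons(\A^{n-1})$. Let $G_0$ be the cone of the counit $\pi^* \pi_* F_0 \to F_0$. It is an extension of $\pi^* Q_0$ by $F_0$, so it is a constructible crystal containing $F_0$. Since $\id \simeq \pi_* \pi^*$, we have $\pi_* G_0 = 0$.

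Let $G$ be the pushout of $F \leftarrow F_0 \to G_0$. It contains $F$, and it is an extension of $i_* i^* F$ by $G_0$. Hence $Q := \pi_* G \simeq (\pi \circ i)_* i^* F$. This lies in $\Cons(\A^{n-1})$ because $\pi \circ i$ is finite. By induction, $Q$ embeds in a constructible crystal $Q'$ with no higher cohomology. Define $F'$ by the exact sequence
\[ 0 \to \pi^* Q \to G \oplus \pi^* Q' \to F' \to 0,\]
where the map to $G$ is the counit. As $\pi^* Q \to \pi^* Q'$ is injective, so is $G \to F'$. Applying $\pi_*$ gives a triangle $Q \to Q \oplus Q' \to \pi_* F'$ whose first component is the identity. Thus $\pi_* F' \simeq Q'$, and $H^q(\A^n,F') = H^q(\A^{n-1},Q') = 0$ for $q > 0$.
\end{proof}

\begin{corollary}
\label{cor:affine}
If $U$ is affine, then $\one \in \Cons(U)$ is admissible in $\Dhol(U)$.
\end{corollary}
\begin{proof}
Choose a closed immersion $i:U \to \A^n$. Given $G \in \Cons(U)$, embed $i_* G$ in $F'$ as in Proposition \ref{prop:acyclic}. Then $G \to i^* F'$ is a monomorphism. The map it induces on $H^q(U,-)$ factors through $H^q(\A^n,F')$, which is zero for $q > 0$.
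\end{proof}

\subsection{Proof of the main theorem}
\label{ss:proof}

It remains to spread admissibility from $\one$ to all constructible crystals. Call $L \in \Cons(U)$ {\em dualisable} if it has a $\otimes$-dual $L^\vee$ lying in $\Cons(U)$. A coherent crystal on a smooth scheme is dualisable, and so is any pullback of one.

\begin{lemma}
\label{lem:etale}
Let $f:U \to X$ be \'etale with $U$ affine, and let $L \in \Cons(U)$ be dualisable. Then $f_! L$ is admissible in $\Dhol(X)$.
\end{lemma}
\begin{proof}
The functor $\lambda = f_!(L \otimes -)$ has right adjoint $\mu = L^\vee \otimes f^*(-)$, and both are $t$-exact. Let $\alpha:\lambda(\one) \to G[q]$ be a map with $G \in \Cons(X)$ and $q > 0$. By Corollary \ref{cor:affine}, its adjoint $\alpha':\one \to \mu G[q]$ is killed by a monomorphism $\mu G \to G_1$. Let $G'$ be the pushout of $G \leftarrow \lambda \mu G \to \lambda G_1$. Then $G \to G'$ is a monomorphism because $\lambda \mu G \to \lambda G_1$ is one. The image of $\alpha$ in $\Hom(\lambda(\one),G'[q])$ is the composite
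\[ \lambda(\one) \xrightarrow{\lambda(\alpha')} \lambda \mu G[q] \to \lambda G_1[q] \to G'[q],\]
which is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:criterion}, we must show that every $F \in \Cons(X)$ is admissible. By noetherian induction, $F$ is an iterated extension of crystals $s_! L$, where $s:Z \to X$ is a locally closed immersion and $L$ is coherent. We may arrange that $Z$ is closed in an affine open subscheme $W \subset X$ and admits an \'etale map to some $\A^m$. It suffices to treat one such $s_! L$.

Extend $Z \to \A^m$ to a map $W \to \A^m$, and put $U = W \times_{\A^m} Z$. Then $U$ is affine. The two projections give an \'etale map $f:U \to X$ and a map $r:U \to Z$. The closed subscheme $Z' = Z \times_{\A^m} Z$ of $U$ contains the diagonal copy of $Z$ as an open and closed subscheme, and on this copy $f = s$ and $r = \id$. Hence $s_! L$ is a direct summand of $f_!(r^* L \otimes \one_{Z'})$, where $\one_{Z'}$ is the direct image of the unit on $Z'$.

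Let $g_1,\dots,g_c$ be equations for $Z'$ in $U$. For $I \subset \{1,\dots,c\}$, let $j_I:U_I \to U$ be the affine open subscheme where $\prod_{i \in I} g_i$ is invertible. Looking at stalks, we see that the alternating complex
\[ 0 \to \bigoplus_{|I| = c} j_{I!} \one \to \dots \to \bigoplus_{|I| = 1} j_{I!} \one \to \one \to \one_{Z'} \to 0\]
is exact in $\Cons(U)$. Apply the exact functor $f_!(r^* L \otimes -)$. We obtain a finite resolution of $f_!(r^* L \otimes \one_{Z'})$ in $\Cons(X)$ by sums of the crystals $(f \circ j_I)_! (r \circ j_I)^* L$. These are admissible by Lemma \ref{lem:etale}. So $s_! L$ lies in the thick subcategory of $D^b(\Cons(X))$ generated by admissible objects, and it is admissible by Lemma \ref{lem:criterion}.
\end{proof}

\section{Some consequences}
\label{sec:consequences}

We first spell out the answer to Grothendieck's question. For $G \in \Cons(X)$ and $f:X \to Y$, write $R^q f_* G$ for the crystal $H^q(f_* G) \in \Cons(Y)$.

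\begin{corollary}
\label{cor:six}
The categories $D^b(\Cons(X))$ carry the six operations and a duality. Here $f^*$ is the termwise pullback of crystals, and $R^0 f_*$ is its right adjoint on $\Cons(-)$. Moreover, every $G \in \Cons(X)$ admits a monomorphism $G \to G'$ in $\Cons(X)$ inducing the zero map on $R^q f_*$ for all $q > 0$. Thus the $R^q f_*$ form a universal $\delta$-functor.
\end{corollary}
\begin{proof}
The operations are transported from $\Dhol$ by Theorem \ref{thm:main}. The functor $f^*$ is computed termwise because it is $t$-exact. Its right adjoint $f_*$ is then left $t$-exact, which gives the claim about $R^0 f_*$.

Represent $f_* G$ by a complex $A^\bullet$ of constructible crystals in degrees $\geq 0$. The counit is represented by a chain map $f^* A^\bullet \to G^\bullet$, where $G \to G^\bullet$ is a resolution in degrees $\geq 0$. Its composite with the projection $G^\bullet \to G^0$ factors through $f^* A^\bullet \to f^* A^0$. By adjunction, $f_* G \to f_* G^0$ factors through $A^0$, so it is zero on $H^q$ for $q > 0$. We take $G' = G^0$.
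\end{proof}

Cohomology can now be computed in two elementary ways. For $E \in \Strat(X)$, let $E(m)_n$ be its value on $X(m)_n$. By $R\Gamma$ of a pro-coherent sheaf we mean the derived limit of $R\Gamma$ of its terms.

\begin{corollary}
\label{cor:amitsur}
For $E \in \Cons(X)$, there are natural isomorphisms
\[ \Ext^q_{\Cons(X)}(\calO_X,E) \simeq H^q(X,E) \simeq H^q \Big( \Tot_m \, R\lim_n R\Gamma\big(X(m)_n, E(m)_n\big) \Big).\]
\end{corollary}
\begin{proof}
The first is Theorem \ref{thm:main}. For the second, compute maps from $\calO_X$ to $E$ in $\calC(X)$ using the second description in \eqref{eq:limits}. The values of $E$ there are the underived pullbacks, by Proposition \ref{prop:tstructure}.
\end{proof}

For $X$ affine and $E = \calO_X$, the complex on the right is the completed Amitsur complex, and the second isomorphism is due to Bhatt \cite[Corollary 4.19]{Bha12}.

\begin{remark}
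Regularity of a holonomic complex can be tested on the cohomology of its restrictions to smooth strata. So the $t$-structure of Proposition \ref{prop:holonomic} restricts to regular holonomic complexes. The constructions of \S \ref{ss:acyclic} and \S \ref{ss:proof} use only the six operations and cones, so Theorem \ref{thm:main} holds for the regular subcategories as well. When $k = \C$, the Riemann--Hilbert correspondence commutes with stalks and hence is $t$-exact. In this way one recovers the theorem of Deligne and, for complex coefficients, that of Nori.
\end{remark}

\end{document}
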